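\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mnorm}[1]{\lVert #1\rVert_{\max}}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\diag}{diag}

\title{Solving All Diagonally Dominant Systems in Nearly-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
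\maketitle

\begin{abstract}
We give a nearly-linear time solver for diagonally dominant linear systems that
need not be symmetric, and whose entries may be complex numbers or matrices of
fixed size. Such solvers were known for Hermitian matrices
[Kyng-Lee-Peng-Sachdeva-Spielman STOC'16] and for real ones [Cohen et al.\ FOCS'18].
The Eulerian sparsifiers behind the second result break down when arcs carry
phases. Our algorithm avoids them by sampling only when it eliminates a vertex.
It extends to all $H$-matrices, while relaxing dominance by a factor of
$1+n^{-o(1)}$ makes the problem as hard as general linear systems. As a
consequence, the time-$t$ distribution of any continuous-time Markov chain with
$m$ transitions and rates at most one can be computed to high accuracy in time
close to $m\sqrt t$.
\end{abstract}

\section{Introduction}

The fast solvers for symmetric diagonally dominant (SDD) systems rest on random
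sampling. Spielman and Teng~\cite{ST04} obtained the first nearly-linear running
time from spectral sparsifiers, and Koutis, Miller and Peng~\cite{KMP11} lowered
it to about $m\log n$. Cohen, Kyng, Pachocki, Peng and Rao~\cite{CKPPR14} then
showed that a sample only has to serve the iteration that uses it, and need not
be a sparsifier. This gave a bound of about $m\log^{1/2}n$, which Jambulapati and
Sidford~\cite{JS21} improved to $m(\log\log n)^{O(1)}$.

These results raise the question of which matrices can be solved so quickly.
There are two known extensions of the SDD class. Kyng et al.~\cite{KLPSS16} allow
complex entries and small blocks, provided the matrix is Hermitian. This covers
connection Laplacians. The work on directed
Laplacians~\cite{CKPPSV16,CKPPRSV17,CKKPPRS18,AJSS19} drops symmetry, provided the
entries are real scalars. It relies on sparsifiers of Eulerian graphs,
see~\cite{PS22,JSSTZ25,PSZZ26} for recent bounds, and negative signs are removed by
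passing to a double cover~\cite{Gremban96}.

No small cover removes arbitrary phases, so a matrix that is neither real nor
Hermitian falls outside both results. Examples are the resolvent of a
non-reversible Markov chain at a complex point, the Laplace transform of a
semi-Markov process, and a connection Laplacian with drift. The approximation
notions of~\cite{AKMPSV20,APPSV23} accommodate one phase shared by all arcs, but
not a separate phase on each. To our knowledge no nearly-linear bound was known for
general dominant matrices, even with scalar entries. One could use iterations
whose length is polynomial in the condition number, or methods for arbitrary
sparse systems, which take about $mn$ operations~\cite{Kelner26}.

In this paper we remove both restrictions at once. Let $M$ be an $n\times n$ array
of blocks $M_{uv}\in\C^{r\times r}$ whose diagonal blocks are invertible. Using the
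spectral norm, set
\[
P_{uv}=\norm{M_{uu}^{-1}M_{uv}}\quad(u\ne v),\qquad P_{uu}=0 .
\]
We call $M$ \emph{$\kappa$-dominant} if every power of $P$ has row sums at most
$\kappa$. Ordinary row diagonal dominance is the case $\kappa=1$. A scalar column
dominant matrix qualifies with $\kappa$ equal to $n$ times the largest ratio of
two diagonal moduli. An \emph{$H$-matrix}, meaning that $P$ has spectral radius
less than one, qualifies with $\kappa=\norm{(I-P)^{-1}}_\infty$. We write $|x|$ for
the Euclidean norm.

\begin{theorem}\label{thm:main}
Fix $r\ge1$. Let $M$ have $m$ nonzero blocks, be $\kappa$-dominant, and have
condition number at most $\kappa$, where $\kappa\ge2$ is given. In
$m\log^{O(1)}(n\kappa)$ time we can construct, with high probability, a routine
that for every vector $b$ and every $0<\eps\le1/2$ returns $x$ with
\[
|x-M^{-1}b|\le\eps\,|M^{-1}b|
\]
in $m\log^{O(1)}(n\kappa)\log(1/\eps)$ time.
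\end{theorem}

This class is a natural endpoint in two senses. By a theorem of Camion and
Hoffman~\cite{CH66}, the scalar $H$-matrices are, up to the order of the equations,
exactly the complex matrices whose invertibility follows from the moduli of their
entries. Also, in the spirit of Kyng and Zhang~\cite{KZ17}, Appendix~\ref{sec:hard}
shows that allowing $P$ to have row sums $1+1/k$ captures every linear system with
a factor $O(k)$ increase in size.

In Appendix~\ref{sec:markov} we apply the solver to Markov chains. For a stochastic
matrix $T$ with $m$ nonzeros, it computes the distribution $p^{T}e^{-t(I-T)}$ to
$\ell_1$ error $\eps$ in $m\sqrt t\log^{O(1)}(nt/\eps)$ time. Expanding in powers of
$T$ takes about $mt$ time, and the usual square-root speedup by Chebyshev
polynomials needs the chain to be reversible.

Our algorithm is an approximate Gaussian elimination. Its rule for eliminating one
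vertex is that of Cohen et al.~\cite{CKKPPRS18}, with labels added to the arcs. They
average many runs of the rule, which multiplies the number of arcs, and then call an
Eulerian sparsifier. We show that one run suffices when leverage scores are small,
and that a vertex splitting step lets us eliminate many vertices without
duplicating arcs. No Eulerian sparsifier is then needed. Keeping leverage scores
small by splitting edges is an idea from the undirected
setting~\cite{KS16,DKPRS17}. The stability of Schur complements, and the use of a norm
built from all levels of the elimination, come from~\cite{CKKPPRS18,PS22}. We include
short proofs of the forms we need.

We do not optimize logarithmic factors, and we do not improve the running times
known for real or for Hermitian matrices. The Hermitian solver of~\cite{KLPSS16} is
used as a subroutine. As in that paper, arithmetic is exact, and operations on
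$r\times r$ matrices, including norms and Cholesky factors, take constant time.

\section{Overview}\label{sec:overview}

We solve $Lx=b$ by the preconditioned Richardson iteration
\begin{equation}\label{eq:step}
x'=x+Z(b-Lx).
\end{equation}
It multiplies the error by $I-ZL$, so the task is to build an operator $Z$ that
is cheap to apply and makes $I-ZL$ a contraction in some norm.

Call a square matrix $L$ \emph{definite} if its Hermitian part is positive
definite. For such $L$, a vector $x$ and a matrix $E$, define
\[
\norm{x}_L=\sqrt{\re x^*Lx},\qquad
\norm{x}_L^{*}=\max_{y\ne0}\frac{|y^*x|}{\norm y_L},\qquad
\norm{E}_L=\max_{x,y\ne0}\frac{|x^*Ey|}{\norm x_L\norm y_L}.
\]
Throughout, $N$ is an upper bound on the sizes and inverse accuracy parameters
of the construction. The notation $\Ot$ hides powers of $\log N$, and
``w.h.p.'' means with probability $1-N^{-c}$ for any chosen constant $c$. The
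matrices we work with are the following.

\begin{definition}
A \emph{labelled graph} $G$ is a directed multigraph, with loops allowed, in which
each arc $e$ has a weight $w_e>0$ and a label $O_e\in\C^{r\times r}$ with
$\norm{O_e}\le1$. At every vertex the incoming and outgoing weights must be equal.
Its matrix $L=L_G$ acts on vectors with blocks $x_u\in\C^r$ by
\[
(Lx)_u=\sum_{e=(u,v)}w_e\,(x_u-O_ex_v).
\]
The \emph{degree} $\deg(v)$ is the weight of the non-loop arcs leaving $v$. We call
$G$ definite if $L$ is.
\end{definition}

Because the weights are balanced,
\begin{equation}\label{eq:energy}
\re x^*Lx=\frac12\sum_e w_e\,q_e(x),\qquad
q_e(x)=|x_u|^2+|x_v|^2-2\re x_u^*O_ex_v\quad\text{for }e=(u,v).
\end{equation}
Because the labels are contractions,
\begin{equation}\label{eq:diff}
|O_ex_v-x_u|^2\le q_e(x)\qquad\text{and}\qquad|O_e^*x_u-x_v|^2\le q_e(x).
\end{equation}
The \emph{leverage score} of an arc of a definite graph is
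$\lev(e)=\max_{x\ne0}w_eq_e(x)/\norm x_L^2$.

Small leverage scores do not make it safe to discard arcs at random, even if the
weights stay balanced. Take $r=1$ and unit weights. Join $u$ to $v$ by $k$ arcs
labelled $e^{i\theta}$ and $k$ arcs labelled $e^{-i\theta}$, and join $v$ to $u$ by
$2k$ arcs labelled $1$. All leverage scores are $O(1/k)$. Now keep a random half of
the arcs from $u$ to $v$, with doubled weights. For $x=(1,1)$ this changes $x^*Lx$ by
about $\sqrt k\,\theta$, whereas $\norm x_L^2\approx k\theta^2$. The relative error is
unbounded as $\theta\to0$. The reason is that the error of one arc is linear in the
differences in~\eqref{eq:diff}, while the norm is quadratic in them. We will sample
only where the error is a product of two differences.

This happens in Gaussian elimination. For a set $C$ of vertices with complement $F$,
write $\Sc(L,C)=L_{CC}-L_{CF}L_{FF}^{-1}L_{FC}$ for the Schur complement. For a vertex
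$v$ of a definite graph, put $\Gamma_v=\deg(v)L_{vv}^{-1}$. The block $L_{vv}$ is
$\deg(v)I$ plus a term $w_e(I-O_e)$ for each loop, so
$\re z^*L_{vv}z\ge\deg(v)|z|^2$ and therefore $\norm{\Gamma_v}\le1$. The \emph{splice}
of non-loop arcs $e=(u,v)$ and $f=(v,u')$ is an arc $(u,u')$ with label
$O_e\Gamma_vO_f$. The formula for the Schur complement now reads as follows.

\begin{fact}\label{fact:exact}
Eliminating $v$ gives the matrix of the labelled graph in which $v$ and its arcs are
replaced by the splices of all pairs $e,f$, with weights $w_ew_f/\deg(v)$.
\end{fact}

This creates too many arcs. The routine in Figure~\ref{fig:pair} uses a random
coupling of the incoming and outgoing weights in place of the product coupling. Each
pass of its loop exhausts an old arc and creates one new arc, so the number of arcs
does not grow. Every remaining vertex keeps its total incoming and outgoing weight, and
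no degree increases. With a balanced search tree each pass takes $O(\log N)$ time.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{6in}
$\textsc{Pair}(G,v)$, where $G$ is a definite labelled graph and $v$ is a vertex.
\begin{enumerate}
\item Give each non-loop arc $g$ at $v$ the residual weight $\rho_g=w_g$.
\item While some residual weight is positive:
\begin{enumerate}
\item Let $g$ have the smallest positive residual weight, and set $\omega=\rho_g$.
\item If $g$ enters $v$, draw an arc $g'$ leaving $v$ with probability proportional to
$\rho_{g'}$. If $g$ leaves $v$, draw an entering arc $g'$ in the same way.
\item Add the splice of $g$ and $g'$ with weight $\omega$. Subtract $\omega$ from
$\rho_g$ and $\rho_{g'}$.
\end{enumerate}
\item Delete $v$ and its arcs.
\end{enumerate}
\end{minipage}}
\caption{Eliminating a vertex by random pairing}\label{fig:pair}
\end{figure}

Call a set of vertices \emph{independent} if no arc joins two distinct members. Our
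main estimate, proved in Section~\ref{sec:moments}, is the following.

\begin{lemma}\label{lem:moments}
Let $G$ be a definite labelled graph on $V$ with matrix $L$, in which every arc has
leverage score at most $\delta\le1$. Let $G'$ result from calling \textsc{Pair} on each
vertex of an independent set $\cI$. Then $L_{G'}=\Sc(L+E,V\setminus\cI)$ for a random
matrix $E$ that w.h.p.\ satisfies $\norm E_L=O(\sqrt\delta\log N)$.
\end{lemma}

To use this repeatedly we need errors to survive further elimination. Let $L$ be
definite and $S=\Sc(L,C)$. Define two ways of extending a vector from $C$ to all
vertices:
\[
Hy=\bigl(y,\,-L_{FF}^{-1}L_{FC}\,y\bigr),\qquad
Ky=\bigl(y,\,-(L_{FF}^*)^{-1}L_{CF}^*\,y\bigr).
\]
They satisfy $LHy=(Sy,0)$ and $L^*Ky=(S^*y,0)$. Hence
\begin{equation}\label{eq:iso}
\norm{Hy}_L=\norm{Ky}_L=\norm y_S .
\end{equation}
In particular $S$ is definite, and a bound $\norm x_L^2\ge\mu|x|^2$ passes from $L$ to $S$.

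\begin{lemma}\label{lem:stable}
Let $L$ be definite and $L'=L+E$ with $\norm E_L\le\eps\le1/4$. Then $S=\Sc(L,C)$ and
$S'=\Sc(L',C)$ satisfy $\norm{S'-S}_S\le2\eps$.
\end{lemma}

\begin{proof}
The matrix $L'$ is definite. Take $\hat x=Kx$ with respect to $L$, and $\hat y=H'y$ with
respect to $L'$. Then $\hat x^*L\hat y=x^*Sy$ and $\hat x^*L'\hat y=x^*S'y$. By~\eqref{eq:iso},
\[
|x^*(S'-S)y|=|\hat x^*E\hat y|
\le\eps\norm{\hat x}_L\,(1-\eps)^{-1/2}\norm{\hat y}_{L'}
\le1.2\,\eps\norm x_S\norm y_{S'} .
\]
Setting $x=y$ gives $\norm y_{S'}^2\le\norm y_S^2+0.3\norm y_S\norm y_{S'}$, so
$\norm y_{S'}\le1.2\norm y_S$. Substituting this back proves the claim.
\end{proof}

Schur complements can be taken in stages, so the two lemmas combine.

\begin{corollary}\label{cor:round}
Let $\eps\le1/4$, and let $\delta=c\,\eps^2/\log^2N$ in Lemma~\ref{lem:moments} for a small
constant $c$. Then w.h.p.\ $G'$ is definite, and for every $C\subseteq V\setminus\cI$ the
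matrix $S=\Sc(L,C)$ satisfies $\norm{\Sc(L_{G'},C)-S}_S\le\eps$.
\end{corollary}

\section{Moments of the Pairing Error}\label{sec:moments}

We prove Lemma~\ref{lem:moments} by writing $E$ as a matrix martingale and bounding its
increments and its two second moments. We use the following inequality.

\begin{lemma}[Matrix Freedman~\cite{Tropp11}]\label{lem:freedman}
Let $A_1,A_2,\ldots$ be a finite martingale difference sequence of $d\times d$ complex
matrices. Suppose that always $\norm{A_i}\le R$, and that
$\sum_i\Ex_{i-1}[A_i^*A_i]$ and $\sum_i\Ex_{i-1}[A_iA_i^*]$ always have norm at most
$\sigma^2$. Here $\Ex_{i-1}$ is the expectation given the past. Then
\[
\Pr\Bigl[\,\Bigl\|\sum_iA_i\Bigr\|\ge t\Bigr]\le2d\exp\Bigl(-\frac{t^2/2}{\sigma^2+Rt/3}\Bigr).
\]
\end{lemma}

Fix $v\in\cI$. Below, $e=(u,v)$ ranges over the non-loop arcs entering $v$, and
$f=(v,u')$ over those leaving it. For vectors $x,y$ put
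\[
X_e=O_e^*x_u-x_v,\qquad Y_f=O_fy_{u'}-y_v .
\]
By~\eqref{eq:diff}, $|X_e|^2\le q_e(x)$ and $|Y_f|^2\le q_f(y)$.

Suppose the weights of the splices are changed by amounts $\Phi_{ef}$, where $\Phi$ has
zero row and column sums. The total weight leaving each vertex is unchanged, so the matrix
of the graph changes by the matrix $E(\Phi)$ given by
\begin{equation}\label{eq:form}
x^*E(\Phi)y=-\sum_{e,f}\Phi_{ef}\,(O_e^*x_u)^*\,\Gamma_v\,(O_fy_{u'})
=-\sum_{e,f}\Phi_{ef}\,X_e^*\,\Gamma_v\,Y_f .
\end{equation}
The second equality uses the zero row and column sums. The first expression shows that
$E(\Phi)$ vanishes on the rows and columns of $\cI$. The second is the promised product of
two differences.

At any point of the loop in \textsc{Pair}, let $\pi_{ef}$ be the weight given so far to the
splice of $e$ and $f$. Let $a$ and $b$ be the vectors of incoming and outgoing residual
weights, and let $D$ be their common sum. Define
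\[
\Pi=\pi+ab^T/D,
\]
omitting the second term when $D=0$. The row and column sums of $\Pi$ never change. It starts
as the product coupling of Fact~\ref{fact:exact} and ends as the coupling chosen by
\textsc{Pair}. Write $\chi_e$ for the indicator vector of $e$.

\begin{lemma}\label{lem:increment}
Consider a pass that selects an entering arc $e$ and draws $f$. If $D=\omega$, then $\Pi$ does
not change. Otherwise $D\ge2\omega$, and $\Pi$ changes by
\[
\Phi=\omega\,(\chi_e-\alpha)(\chi_f-\beta)^T,\qquad
\alpha=\frac{a-\omega\chi_e}{D-\omega},\quad\beta=\frac bD .
\]
The conditional expectation of $\Phi$ is zero.
\end{lemma}

\begin{proof}
All positive residual weights are at least $\omega$. So either $D=\omega$ and one arc is left on
each side, or $D\ge2\omega$. In the second case, the term $ab^T/D$ equals
$(D-\omega)\alpha\beta^T+\omega\chi_e\beta^T$ before the pass and
$\alpha(D\beta-\omega\chi_f)^T$ after it. Also $\pi$ gains $\omega\chi_e\chi_f^T$. Adding these
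changes gives $\Phi$. Finally $\Ex[\chi_f]=\beta$.
\end{proof}

A pass that selects a leaving arc is described in the same way, with the two sides exchanged.
For the next lemma, let $\sigma_v(x)$ be the sum of $w_gq_g(x)$ over the non-loop arcs $g$ at $v$.

\begin{lemma}\label{lem:variance}
Consider a pass that selects $g$ while $s$ arcs at $v$ have positive residual weight, and let
$\Delta=E(\Phi)$ be its increment. Then $\norm\Delta_L\le4\delta$. For every $x$, both
$(\norm{\Delta x}_L^*)^2$ and $(\norm{\Delta^*x}_L^*)^2$ have conditional expectation at most
\[
8\delta\Bigl(w_gq_g(x)+\frac4s\,\sigma_v(x)\Bigr).
\]
\end{lemma}

\begin{proof}
By symmetry let $g=e$ enter $v$, and assume $D\ge2\omega$. By~\eqref{eq:form},
\[
x^*\Delta y=-\omega\,(X_e-\bar X)^*\,\Gamma_v\,(Y_f-\bar Y),\qquad
\bar X=\sum_{e'}\alpha_{e'}X_{e'},\quad\bar Y=\sum_{f'}\beta_{f'}Y_{f'} .
\]
Every arc $h$ with positive residual weight has $w_h\ge\omega$, so
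$\omega q_h(x)\le\delta\norm x_L^2$. As $\alpha$ and $\beta$ are probability vectors on such arcs,
\[
\sqrt\omega\,|X_e-\bar X|\le2\sqrt\delta\,\norm x_L,\qquad
\sqrt\omega\,|Y_f-\bar Y|\le2\sqrt\delta\,\norm y_L .
\]
Using both bounds gives $\norm\Delta_L\le4\delta$.

The $s$ residual weights sum to $2D$, so $\omega/D\le2/s$ and $\omega/(D-\omega)\le4/s$. Using only
the first bound, and that residual weights are at most the original ones,
\[
\Ex\bigl[(\norm{\Delta y}_L^*)^2\bigr]\le4\delta\omega\,\Ex|Y_f-\bar Y|^2
\le4\delta\omega\sum_{f'}\beta_{f'}q_{f'}(y)\le\frac{8\delta}s\,\sigma_v(y).
\]
Using only the second bound,
\[
(\norm{\Delta^*x}_L^*)^2\le4\delta\omega\,|X_e-\bar X|^2
\le8\delta\omega\Bigl(q_e(x)+\sum_{e'}\alpha_{e'}q_{e'}(x)\Bigr)
\le8\delta\Bigl(w_eq_e(x)+\frac4s\,\sigma_v(x)\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
Since $\cI$ is independent, the calls to \textsc{Pair} act on disjoint sets of arcs and do not affect
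each other. Let $E$ be the sum of the increments $\Delta$ of all their passes. It vanishes on the rows
and columns of $\cI$, so Fact~\ref{fact:exact} gives $L_{G'}=\Sc(L+E,V\setminus\cI)$.

At a vertex $v$, each arc is selected at most once and $s$ decreases in every pass. So the bounds of
Lemma~\ref{lem:variance} add up to $O(\delta\log N)\,\sigma_v(x)$, whatever the random choices are. By
independence and~\eqref{eq:energy}, $\sum_{v\in\cI}\sigma_v(x)\le2\norm x_L^2$. Let $U$ be the Hermitian
part of $L$. The matrices $U^{-1/2}\Delta U^{-1/2}$ then satisfy Lemma~\ref{lem:freedman} with
$R=4\delta$ and $\sigma^2=O(\delta\log N)$. Taking $t=O(\sqrt\delta\log N)$ completes the proof.
\end{proof}

\section{Application to Solving Diagonally Dominant Systems}\label{sec:solver}

Corollary~\ref{cor:round} asks for small leverage scores and for an independent set. The first is
arranged by replacing arcs with parallel copies of smaller weight. The number of extra arcs depends on
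the number of vertices, and not on the number of arcs already present. We prove this in
Appendix~\ref{sec:leverage}.

\begin{lemma}\label{lem:split}
Given a definite labelled graph with $n$ vertices and $m$ arcs, and $\delta\le1$, we can w.h.p.\ split its
arcs so that all leverage scores are at most $\delta$. This leaves the matrix unchanged, adds
$\Ot(n/\delta)$ arcs, and takes $\Ot(m+n/\delta)$ time.
\end{lemma}

Since we never sparsify, the graph becomes dense as vertices disappear, and large independent sets need
not exist. We start from a weaker kind of set, as in~\cite{KLPSS16,CKKPPRS18}. Call $\cI$ \emph{loose} if,
for each $v\in\cI$, the non-loop arcs entering $v$ from $\cI$ have total weight at most $\deg(v)/2$.

\begin{lemma}\label{lem:loose}
Every set $F$ of vertices has a loose subset of size at least $|F|/8$, which can be found in linear time.
\end{lemma}

\begin{proof}
Give each non-loop arc $e=(u,v)$ inside $F$ the cost $w_e/\deg(v)$. The total cost is at most $|F|$. Colour
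$F$ greedily with four colours, each time minimizing the cost of the new monochromatic arcs. These arcs then
cost at most $|F|/4$ in all. So at least half of the vertices receive monochromatic cost at most $1/2$. Take
the largest colour class among these vertices.
\end{proof}

We use two further operations. The first makes a loose set $\cI$ independent. For each $v\in\cI$ that receives
non-loop arcs from $\cI$, create a \emph{twin} $v'$ and redirect those arcs to $v'$. Then add one arc $(v',v)$,
with label $I$ and with their total weight. No arc is duplicated, and $\deg(v')\le\deg(v)/2$. Eliminating $\cI$
afterwards thus replaces each of its vertices by at most one vertex, of at most half the degree.

\begin{fact}\label{fact:twin}
Adding twins keeps a labelled graph definite, and does not change its Schur complement onto any set of original
vertices.
\end{fact}

\begin{proof}
The row of $v'$ is a multiple of $x_{v'}-x_v$, so eliminating the twins returns the original matrix. If the sum
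in~\eqref{eq:energy} vanishes in the new graph, then $x_{v'}=x_v$ for all twins. The sum then vanishes in the
original graph as well, so $x=0$.
\end{proof}

The second operation disposes of vertices whose degree has become negligible. To \emph{ground} a set $F_0$,
delete it. The arcs that entered $F_0$ and the arcs that left it have equal total weight. Join their outer ends
greedily by new arcs with label $0$, so that every remaining vertex keeps its incoming and outgoing weight. This
takes linear time and increases neither the number of arcs nor any degree. The new matrix is the principal
submatrix of $L$ outside $F_0$, so it is definite.

\begin{lemma}\label{lem:ground}
Let $F_0$ be disjoint from $C$ and consist of vertices of degree at most $\theta$. Let $S$ and $S'$ be the Schur
complements onto $C$ before and after grounding $F_0$. Then $|x^*(S-S')y|\le\theta\,|F_0|\,|x|\,|y|$ for all $x,y$.
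\end{lemma}

\begin{proof}
We first show that in any definite labelled graph, each block of $\hat y=Hy$ has norm at most $|y|$. For
$v\notin C$ we have $L_{vv}\hat y_v=\sum_fw_fO_f\hat y_{u'}$, summed over non-loop arcs $f=(v,u')$. Hence
$\deg(v)|\hat y_v|\le\sum_fw_f|\hat y_{u'}|$. Suppose the largest block norm exceeded $|y|$. The set $A$ of vertices
attaining it would avoid $C$, and no arc would leave $A$. Then $L_{AA}\hat y_A=0$, contradicting definiteness. The
same bound holds for $Kx$, because $L^*$ is the matrix of the reversed graph with adjoint labels.

Now take $\hat x=Kx$ in the old graph. Take $\hat y=Hy$ in the new graph, and extend it by zero on $F_0$. The vector
$L\hat y$ equals $S'y$ on $C$, has blocks of norm at most $\theta|y|$ on $F_0$, and is zero elsewhere. So
$x^*Sy=\hat x^*L\hat y$ differs from $x^*S'y$ by at most $\theta\,|F_0|\,|x|\,|y|$.
\end{proof}

Figure~\ref{fig:schur} combines these steps. Call a labelled graph \emph{$\mu$-normalized} if every vertex has total
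outgoing weight at most $1$, including loops, and $\norm x_L^2\ge\mu|x|^2$ for all $x$. The first condition implies
$\norm L\le2$.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{6in}
$G'=\textsc{ApproxSchur}(G,C,\eps)$, where $G$ is a $\mu$-normalized graph on $n$ vertices. Below, $F$ always denotes
the current set of vertices outside $C$.
\begin{enumerate}
\item Set $\theta=\eps\mu/(2n)$, $\Lambda=\lceil\log_2(1/\theta)\rceil$ and $T=\lceil8\Lambda\ln(n\Lambda)\rceil+1$.
\item While $F$ is not empty:
\begin{enumerate}
\item Find a loose set $\cI\subseteq F$ by Lemma~\ref{lem:loose}, and add its twins.
\item Split arcs by Lemma~\ref{lem:split}, with the $\delta$ that Corollary~\ref{cor:round} needs for error $\eps/(4T)$.
\item Call \textsc{Pair} on every vertex of $\cI$.
\item Ground the set of vertices of $F$ whose degree is at most $\theta$.
\end{enumerate}
\item Return the current graph.
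\end{enumerate}
\end{minipage}}
\caption{Approximate Schur complement}\label{fig:schur}
\end{figure}

\begin{lemma}\label{lem:schur}
Let $G$ be $\mu$-normalized with $n$ vertices and $m$ arcs, let $S=\Sc(L_G,C)$, and let $\eps\le1/4$. Take
$N\ge m+n+1/\mu+1/\eps$. W.h.p., \textsc{ApproxSchur} runs in $\Ot(m+n/\eps^2)$ time and returns a labelled graph $G'$ on
$C$ with $m+\Ot(n/\eps^2)$ arcs such that
\[
\norm{L_{G'}-S}_S\le\eps .
\]
Each vertex of $C$ keeps its total outgoing weight.
\end{lemma}

\begin{proof}
Give $v\in F$ the potential $\max\{1,\lceil\log_2(\deg(v)/\theta)\rceil\}$, which lies between $1$ and $\Lambda$. Let $\Psi$
be the total potential. Degrees never increase. In one round, each $v\in\cI$ either disappears or leaves a twin of at most half
its degree. If $v$ had potential $1$, that twin is grounded. Otherwise the twin has smaller potential than $v$. So $\Psi$ drops
by at least $|F|/8\ge\Psi/(8\Lambda)$, and there are at most $T$ rounds.

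The set $F$ never grows from one round to the next. So there are at most $2n$ vertices at any time, and at most $n$ vertices are
grounded in total. A round adds at most $n$ arcs for the twins and $\Ot(n/\eps^2)$ arcs by splitting. This gives the bounds on
size and time.

For the error, follow the Schur complement of the current graph onto $C$. It starts at $S$ and ends at $L_{G'}$. Adding twins and
splitting arcs do not change it. By Lemma~\ref{lem:ground} and $\norm y_S^2\ge\mu|y|^2$, all groundings together change it by at most
$n\theta/\mu=\eps/2$ in the norm $\norm\cdot_S$. By Corollary~\ref{cor:round}, one round of pairings changes it by at most $\eps/(4T)$
relative to its current value. As long as the accumulated error is at most $\eps\le1/4$, this is at most $\eps/(2T)$ relative to $S$.
By induction over the rounds, the accumulated error never exceeds $\eps$.
\end{proof}

We next assemble the preconditioner. Let $G_0$ be $\mu$-normalized, with vertex set $V_0$ of size $n$. Put
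$d=\lceil\log_{8/7}n\rceil+1$ and $\eps_0=1/(100d^2)$. Given $G_j$ on $V_j$, with matrix $L_j$, choose a loose set $F_j\subseteq V_j$ by
Lemma~\ref{lem:loose} and set
\[
V_{j+1}=V_j\setminus F_j,\qquad G_{j+1}=\textsc{ApproxSchur}(G_j,V_{j+1},\eps_0).
\]
Then $V_d$ is empty. Write $S_j=\Sc(L_j,V_{j+1})$ and $E_j=L_{j+1}-S_j$. W.h.p.\ $\norm{E_j}_{S_j}\le\eps_0$ for all $j$, and we assume so from
now on. By~\eqref{eq:iso} and induction, every $G_j$ is $(\mu/2)$-normalized. Each has $m+\Ot(n)$ arcs.

Let $H_j$ and $K_j$ be the extensions from $V_{j+1}$ to $V_j$ with respect to $L_j$. Let $W_j$ be the inverse of the $F_j\times F_j$ block of
$L_j$, padded with zeros. Define $Z_d=0$ and
\begin{equation}\label{eq:Z}
Z_j=W_j+H_jZ_{j+1}K_j^* .
\end{equation}
Abbreviate $\norm\cdot_{L_j}$ to $\norm\cdot_j$. We measure the error at all levels at once, using the norm
\[
\mnorm x=\max_{j<d}\,\norm{x|_{V_j}}_j ,\qquad\text{which satisfies}\qquad\sqrt\mu\,|x|\le\mnorm x\le\sqrt2\,|x| .
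\]

\begin{lemma}\label{lem:chain}
For every $x$ we have $\mnorm{(I-Z_0L_0)x}\le\frac14\mnorm x$.
\end{lemma}

\begin{proof}
From~\eqref{eq:iso} and $\norm{E_j}_{S_j}\le\eps_0$ we get
\begin{equation}\label{eq:three}
\norm{H_jy}_j\le(1+\eps_0)\norm y_{j+1},\quad
\norm{K_j^*g}_{j+1}^*\le(1+\eps_0)\norm g_j^*,\quad
\norm{E_jy}_{j+1}^*\le2\eps_0\norm y_{j+1}.
\end{equation}
The vector $z=W_jg$ is supported on $F_j$, where $L_jz$ agrees with $g$. So $\norm z_j^2=\re z^*g$, and $\norm{W_jg}_j\le\norm g_j^*$. Induction
on~\eqref{eq:Z} now gives
\begin{equation}\label{eq:Zbound}
\norm{Z_jg}_j\le d\,(1+\eps_0)^{2d}\norm g_j^* .
\end{equation}

Block elimination gives $(I-W_jL_j)x=H_j(x|_{V_{j+1}})$ and $K_j^*L_jx=S_j(x|_{V_{j+1}})$. Hence
\[
(I-Z_jL_j)x=H_j\bigl(I-Z_{j+1}L_{j+1}+Z_{j+1}E_j\bigr)(x|_{V_{j+1}}).
\]
Unrolling this,
\[
(I-Z_0L_0)x=\sum_{j=0}^{d-2}H_0\cdots H_jZ_{j+1}g_j,\qquad g_j=E_j(x|_{V_{j+1}}),
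\]
where $\norm{g_j}_{j+1}^*\le2\eps_0\mnorm x$. Restrict the $j$th term to $V_i$. For $i\le j$ the result is $H_i\cdots H_jZ_{j+1}g_j$. For $i>j$ it is
$Z_iK_{i-1}^*\cdots K_{j+1}^*g_j$, by~\eqref{eq:Z}. In both cases \eqref{eq:three} and~\eqref{eq:Zbound} bound its $\norm\cdot_i$ norm by
\[
d\,(1+\eps_0)^{3d}\cdot2\eps_0\mnorm x\le3d\,\eps_0\mnorm x .
\]
There are fewer than $d$ terms, and $3d^2\eps_0<1/4$.
\end{proof}

This solves systems that are strictly dominant in both rows and columns.

\begin{lemma}\label{lem:rcdd}
Let $M$ have $m$ nonzero blocks, and diagonal blocks $d_uI$ with
\[
\mu+\max\Bigl\{\sum_{v\ne u}\norm{M_{uv}},\ \sum_{v\ne u}\norm{M_{vu}}\Bigr\}\le d_u\le1 .
\]
Take $N\ge2m/\mu$. In $\Ot(m)$ time we can w.h.p.\ construct a routine that, for every $b$ and $\eps\le1/2$, returns $x$ with
$|x-M^{-1}b|\le\eps|M^{-1}b|$ in $\Ot(m\log(1/\eps))$ time.
\end{lemma}

\begin{proof}
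For each nonzero off-diagonal block, make an arc $(u,v)$ with weight $\norm{M_{uv}}$ and label $-M_{uv}/\norm{M_{uv}}$. The outgoing and incoming weights at $u$
each fall short of $d_u$ by at least $\mu$, and the two shortfalls have the same sum over all $u$. Fill them greedily with at most $2n$ arcs labelled $0$. The
resulting labelled graph has matrix $M$. By~\eqref{eq:energy}, the arcs labelled $0$ make it $\mu$-normalized. Build the sequence $G_j$ from it.

Applying $Z_j$ takes one application of $Z_{j+1}$, two of $W_j$, and $O(m)+\Ot(n)$ further operations. To apply $W_j$, write the $F_j\times F_j$ block of $L_j$ as
$D-A$ with $D$ block diagonal. Since $F_j$ is loose and $\norm{\Gamma_v}\le1$, the matrix $AD^{-1}$ has norm at most $1/2$ with respect to $\sum_v|z_v|$. So the series
$D^{-1}\sum_i(AD^{-1})^i$ converges geometrically. All operators $W_j,H_j,K_j$ have norm $N^{O(1)}$, and there are $d$ levels. Truncating each series after
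$O(d\log N)$ terms therefore gives an operator $Z$ with $\norm{Z-Z_0}\le\sqrt\mu/12$, which can be applied in $\Ot(m)$ time.

By Lemma~\ref{lem:chain} and $\norm{L_0}\le2$, the step~\eqref{eq:step} with this $Z$ halves the error in $\mnorm\cdot$. So $O(\log(N/\eps))$ steps from $x=0$ suffice.
\end{proof}

It remains to scale a general dominant matrix into this form. The scaling depends only on the nonnegative matrix $P$. We find it by the halving method
of~\cite{CKPPSV16,AJSS19}. Let $N=2n\kappa$ and $P_\eta=(1+\eta)I-P$. Call a pair of real vectors $\ell,s$ an \emph{$\eta$-scaling} if all entries of $P_\eta s$ and
$P_\eta^T\ell$ lie in $[1/2,3/2]$.

The matrix $\eta P_\eta^{-1}=\sum_{k\ge0}\eta(1+\eta)^{-k-1}P^k$ is a convex combination of powers of $P$, and so are its own powers. They are therefore all nonnegative, with
row sums at most $\kappa$. It follows that the entries of an $\eta$-scaling lie between $1/(2+2\eta)$ and $2n\kappa/\eta$. Now let $A$ be any block matrix with
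$\norm{A_{uv}}\le P_{uv}$, and consider
\begin{equation}\label{eq:scaled}
\diag(\ell)\,\bigl((1+\eta)I-A\bigr)\,\diag(s).
\end{equation}
Its row $u$ is dominant with margin at least $\ell_u/2$, and its column $v$ with margin at least $s_v/2$. For $N^{-O(1)}\le\eta\le N$, a multiple of it satisfies
Lemma~\ref{lem:rcdd} with $\mu=N^{-O(1)}$, and so does its transpose.

\begin{lemma}\label{lem:scaling}
If $M$ is $\kappa$-dominant, we can w.h.p.\ find an $\eta$-scaling for some $\eta\in[1/(8\kappa),1/(4\kappa)]$ in $\Ot(m)$ time.
\end{lemma}

\begin{proof}
For $\eta=2n\kappa$, the vectors $\ell=s=\one/(1+\eta)$ form an $\eta$-scaling. Given an $\eta$-scaling, \eqref{eq:scaled} with $A=P$ and $r=1$ lets us solve systems in
$P_\eta$ and $P_\eta^T$. We use this to evaluate
\[
P_{\eta/2}^{-1}\one=\frac2\eta\sum_{i\ge1}\Bigl(\frac\eta2P_\eta^{-1}\Bigr)^i\one
\]
and its transposed analogue. The $i$th power here has row and column sums at most $n\kappa2^{-i}$. This bounds both the tail of the series and the growth of errors. So
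$O(\log N)$ solves with accuracy $N^{-O(1)}$ give both vectors to within $N^{-c}$, for any chosen $c$. Their real parts form an $(\eta/2)$-scaling. Repeat this $O(\log N)$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $M=D(I-A)$, where $D$ is the block diagonal of $M$. Then $\norm{A_{uv}}=P_{uv}$ and $\norm{(I-A)^{-1}}=\norm{M^{-1}D}\le\kappa$. We solve $(I-A)x=D^{-1}b$.

Take the scaling of Lemma~\ref{lem:scaling} and let $M_\eta=(1+\eta)I-A$. By~\eqref{eq:scaled} and Lemma~\ref{lem:rcdd}, we can solve systems in $M_\eta$ with relative error
$1/10$ in $\Ot(m)$ time. Since $\eta\kappa\le1/4$, we have $\norm{M_\eta^{-1}}\le4\kappa/3$, and so
\[
\norm{I-M_\eta^{-1}(I-A)}=\eta\norm{M_\eta^{-1}}\le1/3 .
\]
One step of~\eqref{eq:step} with this approximate solver multiplies the Euclidean error by at most $\frac13+\frac1{10}\cdot\frac43<\frac12$. Hence $\lceil\log_2(1/\eps)\rceil$
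steps suffice. All random choices are made before $b$ is seen, and a union bound covers them.
\end{proof}

\appendix

\section{Estimating Leverage Scores}\label{sec:leverage}

We prove Lemma~\ref{lem:split} by the random projection method of Spielman and Srivastava~\cite{SS11}. It needs a solver for the Hermitian part of the matrix.

\begin{theorem}[\cite{KLPSS16}]\label{thm:hermitian}
Fix $r$. Let $U$ be Hermitian and positive definite, with $n$ block rows and $m$ nonzero blocks in $\C^{r\times r}$, and suppose
$U_{vv}\succeq\bigl(\sum_{u\ne v}\norm{U_{uv}}\bigr)I$ for all $v$. Given $b$ and $\eps\le1/2$, a randomized algorithm runs in $m\log^{O(1)}(n)\log(1/\eps)$ time and, with
probability at least $1/2$, returns $x$ with $\norm{x-U^{-1}b}_U\le\eps\norm{U^{-1}b}_U$.
\end{theorem}

Running it $O(\log N)$ times and keeping the output that minimizes $x^*Ux-2\re b^*x$ makes it succeed w.h.p. The Hermitian part $U$ of a definite labelled graph meets the
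hypothesis, because $U_{vv}\succeq\deg(v)I$ and $\sum_{u\ne v}\norm{U_{uv}}\le\deg(v)$.

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Each form $\frac12w_eq_e$ is positive semidefinite and involves at most $2r$ coordinates. Write it as $|B_ex|^2$, where $B_e$ has $2r$ rows. Stack these matrices into $B$, so
that $U=B^*B$ and $\lev(e)=2\norm{B_eU^{-1/2}}^2$.

For a vector $g$ of independent random signs, let $y=U^{-1}B^*g$. The matrix $B_eU^{-1}B^*$ has the same norm as $B_eU^{-1/2}$. So $|B_ey|\ge|c^*g|$ for a fixed vector $c$ with
$|c|^2=\lev(e)/2$. Since $\Ex|c^*g|^4\le3|c|^4$, the Paley--Zygmund inequality gives $w_eq_e(y)\ge\lev(e)/2$ with probability at least $1/12$. Also, $\norm y_U$ is the length of
the projection of $g$ onto a fixed subspace of dimension $nr$. By Hoeffding's inequality, $\norm y_U^2=O(n\log N)$ w.h.p.

Use Theorem~\ref{thm:hermitian} to compute $\tilde y$ with $\norm{\tilde y-y}_U^2\le1/(4m)$. Then $w_eq_e(y)\le2w_eq_e(\tilde y)+1/m$. Do this for $O(\log N)$ independent vectors
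$g$, and set
\[
\tau_e=\frac2m+4\sum_{\tilde y}w_eq_e(\tilde y).
\]
W.h.p.\ $\tau_e\ge\lev(e)$ for all $e$, and by~\eqref{eq:energy} $\sum_e\tau_e=O(n\log^2N)$. Replace each arc $e$ by $\lceil\tau_e/\delta\rceil$ parallel copies that share its weight
equally. This adds at most $\sum_e\tau_e/\delta$ arcs.
\end{proof}

\section{Simulating Markov Chains}\label{sec:markov}

\begin{corollary}
Let $T$ be an $n\times n$ stochastic matrix with $m$ nonzeros, let $p$ be a probability vector,and let $t\ge1$ and $\eps\le1/2$. We can w.h.p.\ compute $p^Te^{-t(I-T)}$ to $\ell_1$ error $\eps$ in
$m\sqrt t\log^{O(1)}(nt/\eps)$ time.
\end{corollary}

\begin{proof}
Let $f(z)=e^{t(z-1)}=\sum_jf_jz^j$ and $R=1+1/t$. Let $\zeta$ range over the $k$ points $Re^{i\phi}$ with $\phi$ a multiple of $2\pi/k$ in $(-\pi,\pi]$. Then
\begin{equation}\label{eq:quad}
\frac1k\sum_\zeta f(\zeta)\,(I-T/\zeta)^{-1}=\sum_{j\ge0}f_j\sum_{l\ge0,\ l\equiv j\ (\mathrm{mod}\ k)}R^{\,j-l}\,T^l .
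\end{equation}
The terms with $l=j$ add up to $f(T)$. If $R^k\ge2$, then for each $j$ the other values of $R^{j-l}$ sum to at most $2R^{-k}(1+R^{2j})$. The $f_j$ are nonnegative, $f(1)=1$,
$f(R^2)\le e^3$ and $\norm{T^l}_\infty=1$. So~\eqref{eq:quad} is within $2(1+e^3)R^{-k}$ of $f(T)$ in $\norm\cdot_\infty$. This is at most $\eps/3$ for $k=O(t\log(1/\eps))$.

Next, $|f(\zeta)|\le\exp(1-2t\phi^2/\pi^2)$ and $\norm{(I-T/\zeta)^{-1}}_\infty\le t+1$. At a further cost of $\eps/3$, we may drop all but the points with
$|\phi|=O(\sqrt{\log(t/\eps)/t})$. There are $O(\sqrt t\log^{3/2}(t/\eps))$ of them.

Each remaining point requires one solve in the complex matrix $I-T^T/\zeta$. It is column dominant, its diagonal entries have moduli between $1/(t+1)$ and $2$, and its condition
number is at most $2n(t+1)$. So Theorem~\ref{thm:main} applies with $\kappa=O(nt)$. Relative accuracy $(\eps/(nt))^{O(1)}$ keeps the total error of these solves below $\eps/3$.
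\end{proof}

\section{Relaxing Dominance}\label{sec:hard}

\begin{fact}
Let $M$ be any nonsingular $n\times n$ matrix with $m$ nonzeros and condition number $\kappa$, and let $k\ge1$ be an integer. Solving $Mx=b$ reduces to solving a system with
$O(m+nk)$ nonzeros and condition number $\kappa(nk)^{O(1)}$, which has unit diagonal and in which the off-diagonal moduli of each row sum to at most $1+1/k$.
\end{fact}

\begin{proof}
Scale the system so that $\norm M_\infty=1$. Introduce vectors $y_0,\ldots,y_{k-1}$ and the equations
\[
y_0=\tfrac12(I-M)x,\qquad y_j=2^{1/k}y_{j-1}\quad(0<j<k),\qquad x=2^{1/k}y_{k-1}+b .
\]
The off-diagonal sums are at most $2^{1/k}\le1+1/k$, and eliminating the $y_j$ gives back $Mx=b$. For an arbitrary right-hand side, the same elimination finds $x$ by applying
$M^{-1}$ once, and then finds the $y_j$ by substitution. As $\norm{M^{-1}}\le\kappa\sqrt n$, this bounds the condition number.
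\end{proof}

Taking $k=n^{o(1)}$ shows that extending Theorem~\ref{thm:main} to such nearly dominant matrices would solve every system with polynomially bounded condition number in
$m^{1+o(1)}\log(1/\eps)$ time.

\end{document}
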